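\documentclass[aps,preprint,floatfix]{revtex4-1}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}

\title{Potts and percolation models on bowtie lattices with arbitrary cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, with proof, the critical frontier of the Potts model on bowtie
lattices whose two triangular cells contain arbitrary connected ferromagnetic
networks. The cells may differ, may be nonplanar, and may contain multispin
interactions. For every real $q\ge1$ the frontier is $\rho_L\rho_R=1$, where
$\rho$ is a ratio of connection weights of a single cell. This establishes the
Potts frontiers proposed for the homogeneous, inhomogeneous and asymmetric
bowtie lattices, including those derived with negative bond weights, and it
gives new ones. The proof rests on a second result: on every periodic planar
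lattice, solvable or not, the positive root of the Jacobsen--Scullard critical
polynomial converges to the critical point, uniformly in the shape of the basis.
\end{abstract}
\maketitle

\section{Introduction}

Let each site of a lattice carry a spin with $q$ values. The ferromagnetic
Potts model \cite{Wu} is defined by the reduced Hamiltonian
\begin{equation}
-{\mathcal H}/k_BT=K\sum_e J_e\,\delta_e ,\qquad K>0,\quad J_e>0 .
\end{equation}
Here an interaction $e$ is a set of two or more sites, and $\delta_e$ is 1 if
the spins of $e$ agree and 0 otherwise. An interaction of two sites is a bond.
Expanding in the weights $v_e=e^{KJ_e}-1$ gives the random-cluster model
\cite{FK,many}
\begin{equation}
Z=\sum_\omega q^{N_c(\omega)}\prod_e v_e^{\,\omega_e},
\end{equation}
where $\omega_e=1$ if $e$ is occupied, $\omega_e=0$ if it is vacant, and $N_c$
counts the clusters. We allow any real $q\ge1$. The case $q=1$ is percolation
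with probabilities $v_e/(1+v_e)$. The critical point $K_c$ is the threshold for
an infinite cluster. For integer $q\ge2$ it is also the onset of spontaneous
magnetization.

Most exact critical points come from lattices made of triangular cells. Let $A$
be the weight with which no two corners of a cell are joined inside it, and $C$
the weight with which all three are. In a self-dual arrangement of cells,
duality singles out the point \cite{WuLin,CL,Ziff}
\begin{equation}
qA=C. \label{qAC}
\end{equation}
Wierman \cite{Wierman} solved bond percolation on the bowtie-A lattice by
splitting each diagonal into two parallel bonds. Ziff and Scullard \cite{ZS}
added the bowtie-B, C and D lattices. Ding, Wang and Li \cite{DWL} applied
(\ref{qAC}) to these four lattices and obtained their Potts frontiers, which
they compared with known results at $q=1,2$ and with simulations.

Ziff, Scullard, Wierman and Sedlock \cite{ZSWS} then split the diagonal
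unequally. This gave percolation frontiers for a bowtie lattice with five
different bonds and for asymmetric bowtie lattices. Scullard and Jacobsen
\cite{SJbow} carried these formulas over to general $q$. In much of the
parameter space one of the two split bonds has a negative weight, and
Ref.~\cite{ZSWS} states the result there as a conjecture.

The rigorous results are narrower. Bollob\'as and Riordan \cite{BR} proved that
self-duality implies criticality for $q=1$ and nonnegative weights.
Duminil-Copin, Raoufi and Tassion \cite{DRT} proved for $q\ge1$ that the
transition is sharp, and related the critical points of a periodic planar graph
and its dual. Neither work treats negative weights. A recent benchmark study
\cite{bench} reports machine-generated arguments that were judged to settle the
five-bond problem at $q=1$. The method described there, like ours, passes from
an exact finite-size identity to the infinite system. We do not claim that case
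as new.

For unsolved lattices, Jacobsen and Scullard \cite{JS} introduced the critical
polynomial
\begin{equation}
P=Z_2-qZ_0 . \label{P}
\end{equation}
It is defined on a torus, called the basis. $Z_r$ is the total weight of the
configurations whose clusters wrap in exactly $r$ independent directions. Their
method rests on the conjecture that the root of $P$ tends to $K_c$ as the basis
grows \cite{SJrev,Jac}. For $q=1$, Mertens and Ziff \cite{MZ} related $P$ to
Euler's formula, and inferred the convergence from the step-function limit of
the wrapping probabilities.

In this paper we prove one formula for all bowtie lattices with two arbitrary
cells and all $q\ge1$ (Theorem~\ref{bow}). In Sec.~\ref{frontier} we show that
$P$ vanishes on this frontier for every basis. That step is algebraic, so
negative weights do no harm. In Sec.~\ref{wrap} we prove the convergence
conjecture for $q\ge1$ (Theorem~\ref{poly}), for a class of lattices that
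includes nonplanar cells. That step involves only the physical, positive
weights, and builds on Ref.~\cite{DRT}. Section~\ref{at} treats the model on
the frontier itself.

\section{Critical frontier on bowtie lattices}
\label{frontier}

The bowtie-generating lattice has one triangular cell for each point
$(i,j)\in\mathbb Z^2$, which we call the center of the cell. Corner 0 is the
apex, and corners 1 and 2 are the ends of the base:
\begin{equation}
\begin{array}{lll}
i\mbox{ even (type $L$):}\quad&\mbox{apex }(i-\frac12,j),\quad&
\mbox{base }(i+\frac12,j\pm\frac12),\\[2pt]
i\mbox{ odd (type $R$):}&\mbox{apex }(i+\frac12,j),&
\mbox{base }(i-\frac12,j\pm\frac12).
\end{array}\label{geom}
\end{equation}
We bend the bases slightly inward, so that cells meet only at corners. The gaps
between cells are called faces. There is a two-sided face at each point
$(2m+\frac12,j)$ and a four-sided face at each point
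$(2m-\frac12,j+\frac12)$.

All $L$ cells hold copies of one finite connected network, made of the three
corners, any internal sites, and any interactions among these. All $R$ cells
hold copies of another such network. A cell has five states: no corners joined,
corner $\alpha$ apart and the other two joined ($\alpha=0,1,2$), or all corners
joined. Their weights $A$, $B_\alpha$ and $C$ are sums of
$\prod_e v_e^{\,\omega_e}$ over the configurations of the cell, with a factor
$q$ for each cluster that contains no corner. Define
\begin{equation}
S=B_1+B_2,\qquad \rho=\frac{C+S}{qA+S}. \label{rho}
\end{equation}

\begin{theorem}\label{bow}
Let $q\ge1$. For any two such networks and any couplings $J_e>0$, the equation
\begin{equation}
\rho_L\,\rho_R=1 \label{main}
\end{equation}
has exactly one root $K>0$, and this root is $K_c$. If $\rho_L\rho_R<1$,
connection probabilities decay exponentially. If $\rho_L\rho_R>1$, there is
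almost surely an infinite cluster. On the frontier (\ref{main}), the
infinite-volume state with free boundary conditions has no infinite cluster.
\end{theorem}

\subsection{Duality on the torus}
\label{duality}

We combine the cell duality of Ref.~\cite{WuLin} with Euler's formula on the
torus, which is used in a similar way in Refs.~\cite{BDC,MZ}. Here the five
weights of a cell may be arbitrary complex numbers.

Take the quotient of the lattice by a rank-two group $\Gamma$ of its periods.
The resulting torus has as many corners as cells, say $N$. Draw the state of
each cell with zero, one or two arcs joining its corners. Suppose that the
resulting graph has $N_a$ arcs and $k$ components, and wraps in $r$ independent
directions. It has $N_a-N+k$ independent cycles, and the cycles that bound
regions form a subspace of codimension $r$. Its complement therefore has
\begin{equation}
k^*=1+(N_a-N+k)-r \label{euler}
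\end{equation}
components. These wrap in $2-r$ independent directions.

The components of the complement are the clusters of a dual model, whose
corners are the faces. Corner $\alpha$ of a dual cell is the face opposite
corner $\alpha$ of the original cell. The states ``none joined'' and ``all
joined'' are exchanged, and the state ``$\alpha$ apart'' is preserved. Let $W$
be the weight of the state of a cell. If that state has $n$ arcs, give its dual
the weight $W^*=q^{1-n}W$, so that
\begin{equation}
A^*=C/q,\qquad B^*_\alpha=B_\alpha,\qquad C^*=qA. \label{dualw}
\end{equation}
By (\ref{euler}),
\begin{equation}
q^k\prod W=q^{r-1}\,q^{k^*}\prod W^* .
\end{equation}
Summing over the configurations with $r=2$ gives $Z_2=qZ_0^*$.

Now assume that every cell satisfies $qA=C$, so that (\ref{dualw}) leaves its
weights unchanged. By (\ref{geom}), the face opposite the corner $z$ of the cell
with center $c$ lies at $2c-z$. Hence the map $z\mapsto-z$ carries the cell at
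$c$ to the dual of the cell at $-c$, and it respects the labels of the corners.
These two cells have the same type. The map preserves $\Gamma$ and the number
of wrapping directions. It follows that $Z_0^*=Z_0$, and so
\begin{equation}
Z_2=qZ_0. \label{balance}
\end{equation}

\subsection{Arbitrary cells}
\label{cells}

Add a bond of weight $y-1$ along the base of a cell. This leaves $A$ and $S$
unchanged and turns $C$ into $yC+(y-1)S$. Thus
\begin{equation}
\rho\to y\rho . \label{par}
\end{equation}
Note also that $\rho=1$ is the same condition as $qA=C$.

Suppose that (\ref{main}) holds, and put $y=1/\rho_L=\rho_R$. Following
Ref.~\cite{ZSWS}, we insert two auxiliary bonds in each two-sided face. One has
weight $y-1$ and is assigned to the $L$ cell. The other has weight $y^{-1}-1$
and is assigned to the $R$ cell. Unless $y=1$, one of these weights is
negative. By (\ref{par}), both enlarged cells satisfy $qA=C$, so
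(\ref{balance}) holds for the enlarged lattice.

The auxiliary bonds do not change any $Z_r$. Indeed, fix everything except one
auxiliary pair. The three configurations in which at least one bond of the pair
is occupied have the same clusters and the same $r$, and their weights add up
to
\begin{equation}
(y-1)+(y^{-1}-1)+(y-1)(y^{-1}-1)=0. \label{cancel}
\end{equation}
Only the configuration with both bonds vacant remains. Hence, on the original
lattice,
\begin{equation}
\rho_L\rho_R=1\quad\Longrightarrow\quad P=0\ \mbox{ for every basis}.
\label{persist}
\end{equation}

As $K\to0$, the weights $C$ and $S$ vanish while $A$ does not, so $\rho\to0$. As
$K\to\infty$, the fully occupied configuration dominates all others. It
contributes to $C$, so $\rho\to\infty$. Thus (\ref{main}) has a root. By
(\ref{persist}) and Theorem~\ref{poly} below, every root equals $K_c$. By
continuity, $\rho_L\rho_R-1$ has the sign of $K-K_c$. The remaining assertions
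of Theorem~\ref{bow} are proved in Lemma~\ref{sharp} and Sec.~\ref{at}.

The argument also applies when the pair of networks varies periodically from
row to row. It locates $K_c$ whenever rows $j$ and $-j$ are alike and every row
satisfies (\ref{main}). This covers the lattices of Refs.~\cite{ZSWS,SJbow} in
which alternate rows are rotated by $180^\circ$.

\subsection{Bowtie-A lattice}

Let a cell contain two bonds from the apex to the base, with couplings $K_1$
and $K_2$, and a three-spin coupling $M\ge0$ among its corners. With
$v_i=e^{K_i}-1$ we have $A=1$, $S=v_1+v_2$ and $C+S=e^{K_1+K_2+M}-1$. Take two
such cells and a diagonal bond with coupling $K_5\ge0$. Equations (\ref{main})
and (\ref{par}) give the frontier with seven independent couplings
\begin{equation}
e^{K_5}\big(e^{K_1+K_2+M_L}-1\big)\big(e^{K_3+K_4+M_R}-1\big)
=(q+v_1+v_2)(q+v_3+v_4). \label{seven}
\end{equation}
For $M_L=M_R=0$ this is the five-bond formula of Refs.~\cite{ZSWS,SJbow}. If
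the five bonds also have a common weight $v$, it becomes
\begin{equation}
(1+v)\,\rho_w^2=1,\qquad \rho_w=\frac{v^2+2v}{q+2v},
\end{equation}
which is equivalent to the bowtie-A frontier of Ref.~\cite{DWL}.

\subsection{Bowtie-B, bowtie-C and bowtie-D lattices}

The cell of the bowtie-D lattice has two internal sites. They form a triangle
with the apex, and each is bonded to a different end of the base. For uniform
weight $v$, its weights are \cite{DWL} $A=q^2+5qv+8v^2+v^3$, $C=3v^4+v^5$ and
$S=2qv^2+8v^3+2v^4$. Hence
\begin{equation}
\rho_D=\frac{2qv^2+8v^3+5v^4+v^5}{q^3+5q^2v+10qv^2+(q+8)v^3+2v^4}.
\end{equation}
The bowtie-B lattice has an extra bond along each common base. The bowtie-C
lattice has an extra bond between adjacent apexes. Attaching a bond to an apex
multiplies $C$ and $S$ by $v$ and turns $A$ into $(q+v)A+S$. It therefore
multiplies $\rho$ by $v/(q+v)$. The three frontiers are
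\begin{equation}
(1+v)\rho_D^2=1\ \ \mbox{(B)},\qquad
v\rho_D^2=q+v\ \ \mbox{(C)},\qquad
\rho_D=1\ \ \mbox{(D)},
\end{equation}
in agreement with Ref.~\cite{DWL}.

\subsection{Asymmetric and nonplanar bowtie lattices}

Any two cells may be paired. For example, $(1+v)\rho_w\rho_D=1$ expands to the
first asymmetric frontier tabulated in Ref.~\cite{SJbow}.

For a nonplanar example, let $L$ have two internal sites, each bonded to all
three corners. One such star has $(A,B_\alpha,C)=(q+3v,v^2,v^3)$. Two of them
give
\begin{equation}
A=(q+3v)^2,\quad S=4qv^2+12v^3+2v^4,\quad C=2qv^3+12v^4+6v^5+v^6 .
\end{equation}
Let $R$ consist of the two bonds from the apex to the base. The lattice has a
$K_{3,3}$ minor, and its exact frontier is
\begin{eqnarray}
&&(v^2+2v)\left[4qv^2+(2q+12)v^3+14v^4+6v^5+v^6\right]\nonumber\\
&&\qquad=(q+2v)\left[q(q+3v)^2+4qv^2+12v^3+2v^4\right].
\end{eqnarray}
Its bond percolation threshold is $p_c=v/(1+v)$, where $v$ is the positive root
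of
\begin{equation}
v^8+8v^7+26v^6+38v^5+6v^4-30v^3-25v^2-8v-1=0 .
\end{equation}

\section{Wrapping weights and the critical point}
\label{wrap}

In this section we assume neither self-duality nor any symmetry other than
periodicity. Consider a locally finite, doubly periodic family of polygonal
cells in the plane, with connected union. Each cell has at least two corners,
and cells meet only at corners. A cell with two or three corners holds any
finite connected network containing its corners. A cell with more corners holds
a single interaction of all its corners. The networks and couplings are
periodic.

This class contains the lattices of Sec.~\ref{frontier}. It contains every
connected periodic planar graph, with one cell per bond. At $q=1$ it also
contains planar site percolation, with one cell per site and corners at the
midpoints of the edges.

For a basis defined by a group $\Gamma$ of periods, let $a$ be a shortest
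nonzero vector of $\Gamma$. Put $s=|a|$, and write the area of the torus as
$sh$. Then $h\ge\sqrt3\,s/2$.

\begin{theorem}\label{poly}
Let $q\ge1$. For every basis, $P$ has exactly one zero $K_\Gamma$ in
$(0,\infty)$. For every $K\ne K_c$ there are $c>0$ and $s_0$ such that all
bases with $s\ge s_0$ satisfy
\begin{equation}
Z_2/Z_0\le e^{-ch}\ \ \mbox{if }K<K_c,\qquad
Z_2/Z_0\ge e^{ch}\ \ \mbox{if }K>K_c. \label{ratio}
\end{equation}
Consequently $K_\Gamma\to K_c$ as $s\to\infty$, uniformly in the shape of the
basis. In particular, a positive root shared by bases with arbitrarily large
$s$ is exactly $K_c$.
\end{theorem}

\subsection{Known results used in the proof}

We use three standard properties of the model with $q\ge1$ \cite{book,many}.

(P1) Finite-volume measures satisfy the FKG lattice condition, so they are
monotonic and positively associated. Given the configuration outside a finite
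set of cells, the law inside lies stochastically between the free and the wired
measures.

(P2) The free and wired infinite-volume limits $\phi^0\le\phi^1$ exist. They
are periodic, ergodic and stochastically increasing in $K$. They coincide for
all but countably many $K$.

(P3) Given all other interactions, $e$ is occupied with a probability between
$v_e/(v_e+q^{|e|-1})$ and $v_e/(1+v_e)$.

The usual proofs apply to multispin interactions because $N_c$ remains
supermodular. To see this, replace each $e$ by a tree of bonds that are
switched together.

We also use three results of Ref.~\cite{DRT}.

(D1) (Theorem 1.1 there.) Let $\mu$ be a monotonic measure on finitely many
variables $\omega_e$, and let $f$ be increasing with values in $[0,1]$. If a
decision tree determines $f$ and reads $\omega_e$ with probability $d_e$, then
${\rm Var}(f)\le\sum_e d_e\,{\rm Cov}(f,\omega_e)$.

(D2) (Lemma 3.1, after rescaling.) Let $f_n$ be a convergent, uniformly bounded
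sequence of nonnegative increasing differentiable functions on a compact
interval. Suppose that $f_n'\ge c\,nf_n/\sum_{j<n}f_j$ for some $c>0$ and all
$n\ge1$. Then there is a point of the interval below which $f_n$ decays
exponentially in $n$, and above which $\lim f_n>0$.

(D3) (Theorem 1.5, due to Sheffield \cite{Sheffield}.) Consider a periodic,
positively associated bond measure on a doubly periodic planar graph. It is
impossible that the configuration and its dual both have, almost surely, a
unique infinite cluster.

\subsection{Exponential decay on both sides of the critical point}

Our lattices need not be planar, so they need not have a dual graph. We
therefore project the configuration onto a planar one. Let $G$ be the plane
graph formed by the corners and sides of the cells. Call a side open if its two
ends are joined inside its cell. This defines a bond configuration $\eta$ on
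$G$, which is an increasing function of $\omega$.

By our assumption on the cells, two corners are connected in $\eta$ exactly
when they are connected in $\omega$. On a torus, $\eta$ and $\omega$ have the
same $r$. Let $\eta^*$ be the dual configuration on $G^*$, whose vertices are
the faces and the interiors of the cells. It is a decreasing function of
$\omega$. For triangular cells it joins the faces exactly as the dual model of
Sec.~\ref{duality} does.

We say that a cell controls its sides and their dual edges. Choose the unit of
length so that each cell, together with the edges it controls, has diameter at
most 1.

\begin{lemma}\label{coex}
Under $\phi^0$ or $\phi^1$, the configurations $\eta$ and $\eta^*$ cannot both
have an infinite cluster.
\end{lemma}

{\it Proof.} Occupying all interactions of finitely many cells opens all edges
of $G$ that they control. Emptying these cells opens all edges of $G^*$ that
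they control. By (P3), either change has finite cost, and neither affects other
edges. The Burton--Keane argument \cite{BK}, applied to finite connected blocks
of such edges, shows that $\eta$ and $\eta^*$ each have at most one infinite
cluster. By ergodicity, each has one with probability 0 or 1. The law of $\eta$
is positively associated, since $\eta$ is increasing in $\omega$. Now apply
(D3). $\square$

We treat $\eta$ and $\eta^*$ together. For a vertex $x$ of the corresponding
graph, let $E_n(x)$ be the event that an open path joins $x$ to a vertex at
distance at least $n$. Let $\mu_n^x$ be the measure on the cells contained in
the disk of radius $4n$ about $x$. It is taken wired for $\eta$ and free for
$\eta^*$. Put $\theta_n(x)=\mu_n^x(E_n(x))$ and $\theta_0(x)=1$.

Write $\phi$ for $\phi^1$ in the case of $\eta$, and for $\phi^0$ in the case
of $\eta^*$. For $m\le n$, (P1) gives
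$\phi(x\leftrightarrow\infty)\le\theta_n(x)\le\mu_n^x(E_m(x))$. Letting $n$ and
then $m$ tend to infinity, we get
\begin{equation}
\theta_n(x)\to\phi(x\leftrightarrow\infty). \label{limit}
\end{equation}
Let $f_n$ be the sum of $\theta_n(x)$ over the vertices of one unit cell of the
lattice.

\begin{lemma}\label{sharp}
We have $0<K_c<\infty$. The sequence $f_n$ decays exponentially for $\eta$ if
$K<K_c$, and for $\eta^*$ if $K>K_c$. In the latter case $\eta$ has an infinite
cluster under both $\phi^0$ and $\phi^1$.
\end{lemma}

{\it Proof.} We adapt the exploration of Ref.~\cite{DRT} by reading whole cells
at a time. Restrict $K$ to a compact interval in $(0,\infty)$. The positive
constants $c_1,c_2,\dots$ do not depend on $n$.

For each integer $0\le k<n$, define a decision tree as follows. Begin by
marking the set $V_k$ of vertices whose distance from $x$ lies in $[k,k+1)$.
For each marked vertex at distance less than $n$ from $x$, read all
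interactions in the cells that control its edges. Then mark the other ends of
its open edges, and repeat. Edges have length at most 1, so a path from $x$ to
distance $n$ must meet $V_k$. The tree therefore determines $E_n(x)$.

An interaction $e$ is read only if some vertex $z$ with $|z-x|<n$, on an edge
controlled by the cell of $e$, is connected to $V_k$. There are boundedly many
such $z$. The connection implies $E_j(z)$ with
\[
j=\max\big\{0,\big\lfloor\,\big||z-x|-k\big|\,\big\rfloor-1\big\}<n .
\]
For a given $z$, each value of $j$ arises from at most four values of $k$. If
$j\le n/2$, the disk that defines $\mu_j^z$ lies inside the disk that defines
$\mu_n^x$. Then (P1) gives $\mu_n^x(E_j(z))\le\theta_j(z)\le f_j$. Since
$E_j(z)$ decreases with $j$, the terms with $j>n/2$ at most double the sum over
$j$. Hence the probabilities $d_e(k)$ that tree $k$ reads $e$ satisfy
\begin{equation}
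\sum_{k<n}d_e(k)\le c_1\sum_{j<n}f_j .
\end{equation}

Apply (D1) to the indicator of $E_n(x)$ and sum over $k$. For $\eta^*$ we use
the variables $1-\omega_e$, whose law is also monotonic. In both cases,
\begin{equation}
n\,\theta_n(x)\,[1-\theta_n(x)]\le c_1\Big(\sum_{j<n}f_j\Big)
\sum_e\big|{\rm Cov}(1_{E_n(x)},\omega_e)\big| .
\end{equation}
By (P3), $x$ is isolated with probability at least $c_2$, so
$1-\theta_n(x)\ge c_2$. Moreover,
\begin{equation}
\frac{d\theta_n(x)}{dK}=\sum_e\frac{J_e}{1-e^{-KJ_e}}\,
{\rm Cov}(1_{E_n(x)},\omega_e).
\end{equation}
The covariances are all nonnegative for $\eta$ and all nonpositive for
$\eta^*$. Summing over $x$ gives
\begin{equation}
\pm\frac{df_n}{dK}\ge c_3\,\frac{nf_n}{\sum_{j<n}f_j},
\end{equation}
with the upper sign for $\eta$ and the lower sign for $\eta^*$.

By definition, $K_c$ is the infimum of the $K$ at which $\eta$ percolates under
$\phi^1$. Let $K_c^*$ be the supremum of the $K$ at which $\eta^*$ percolates
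under $\phi^0$. Use (D2) and (\ref{limit}), in the variable $K$ for $\eta$ and
$-K$ for $\eta^*$. This gives exponential decay for $\eta$ when $K<K_c$, and
for $\eta^*$ when $K>K_c^*$.

It remains to show that $K_c=K_c^*$. If $K<K_c$, exponential decay and the
Borel--Cantelli lemma show that only finitely many open circuits of $\eta$
surround a given point. Then $\eta^*$ percolates, so $K_c\le K_c^*$. If the
inequality were strict, (P2) would provide a $K$ between the two with
$\phi^0=\phi^1$. Both $\eta$ and $\eta^*$ would percolate there, contrary to
Lemma~\ref{coex}. Thus $K_c=K_c^*$.

For $K>K_c$, the same circuit argument applied to $\eta^*$ shows that $\eta$
percolates under $\phi^0$, and hence under $\phi^1$. Finally, (P3) and
comparison with independent percolation of cells give $K_c>0$ and
$K_c^*<\infty$. $\square$

\subsection{Convergence of the critical polynomial}

We now prove Theorem~\ref{poly}. Put
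$U=\sum_eJ_e\omega_e/(1-e^{-KJ_e})$, which is increasing in $\omega$. The event
$r=2$ is increasing and the event $r=0$ is decreasing. Positive association
gives
\begin{equation}
\frac{d}{dK}\ln\frac{Z_2}{Z_0}
=\langle U\,|\,r=2\rangle-\langle U\,|\,r=0\rangle\ge0 .
\end{equation}
The empty configuration has $r=0$ and the full one has $r=2$. Thus $Z_2/Z_0$
runs from 0 to $\infty$ as $K$ does. Being analytic, it is strictly increasing,
so $K_\Gamma$ exists and is unique.

Fix $K<K_c$, take $s$ large, and put $n=\lfloor s/20\rfloor$. Disks of radius
$4n$ embed in the torus. By (P1) and Lemma~\ref{sharp}, there is a $\gamma>0$
such that $E_n(x)$ has probability at most $\epsilon=e^{-\gamma n}$. This
remains true after conditioning on all cells not contained in the disk of
radius $4n$ about $x$.

If no $E_n(x)$ occurs, then no cluster wraps. The torus has at most $c_4sh$
vertices, so positive association gives
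\begin{equation}
Z_0/Z\ge(1-\epsilon)^{c_4sh}\ge e^{-2c_4s\epsilon h}. \label{low}
\end{equation}

Next draw $m=\lfloor h/(10n)\rfloor$ closed straight lines parallel to $a$, at
mutual distances at least $10n$. We have $m\ge1$, and so $m\ge h/(20n)$. Let
$F_i$ be the event that $E_n(x)$ occurs for some $x$ within distance 1 of line
$i$. If $r=2$, some open cycle has a winding vector that is not parallel to
$a$. This cycle crosses every line, so all the $F_i$ occur.

The event $F_i$ depends only on cells within distance $n+2$ of line $i$. None
of these cells lies in a disk of radius $4n$ about a vertex within distance 1
of another line. At most $c_5s$ vertices lie within distance 1 of a line. Hence
$F_i$ has probability at most $c_5s\epsilon$ given $F_1,\dots,F_{i-1}$, and
\begin{equation}
Z_2/Z\le(c_5s\epsilon)^m . \label{up}
\end{equation}

For large $s$ we have $c_5s\epsilon\le e^{-\gamma n/2}$ and
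$2c_4s\epsilon\le\gamma/80$. Dividing (\ref{up}) by (\ref{low}) then gives
\begin{equation}
Z_2/Z_0\le e^{-\gamma h/40}\,e^{\gamma h/80}=e^{-\gamma h/80}.
\end{equation}
For $K>K_c$, apply the same argument to $\eta^*$. It wraps in $2-r$ directions,
so $Z_0$ and $Z_2$ exchange roles. This proves (\ref{ratio}).

Finally, take any $0<\delta<K_c$. For all large $s$, (\ref{ratio}) shows that
$Z_2/Z_0$ is less than $q$ at $K_c-\delta$ and greater than $q$ at
$K_c+\delta$. Hence $|K_\Gamma-K_c|<\delta$. $\square$

The eigenvalue method of Ref.~\cite{Jac} lets $h\to\infty$ at fixed $a$, and
looks for a $K$ at which $Z_2$ and $Z_0$ grow at the same exponential rate. By
(\ref{ratio}) and monotonicity in $K$, any such value also tends to $K_c$ as
$|a|\to\infty$.

\section{Absence of percolation on the frontier}
\label{at}

We return to the bowtie lattices and prove the last assertion of
Theorem~\ref{bow}. Assume (\ref{main}). Let $\Lambda_n$ consist of the cells
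with $-2n\le i\le2n+1$ and $|j|\le n$, with free boundary conditions. Fix a
four-sided face $z$, and consider the event that $\eta^*$ joins $z$ to the
outside of $\Lambda_n$.

Insert the auxiliary bonds of Sec.~\ref{cells}. In $\Lambda_n$ they all come in
pairs. By (\ref{cancel}), they change neither the weight of this event nor the
partition sum.

In the plane, (\ref{euler}) holds with $r=0$, where $N$ counts the corners and
the outside counts as one face. The weight of a configuration is therefore a
constant times $q^{k^*}\prod W^*$. The map $z\mapsto-z$ turns this dual model
into the enlarged model on $-\Lambda_n$, with all boundary corners wired
together.

We can now remove the auxiliary bonds again. Those in the interior of
$-\Lambda_n$ cancel in pairs. Those in its first and last columns join two
wired corners, so each contributes only a constant factor $y$ or $y^{-1}$. We
obtain an identity between two true probabilities,
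\begin{equation}
\phi^0_{\Lambda_n}(z\leftrightarrow\mbox{outside in }\eta^*)
=\phi^1_{-\Lambda_n}(-z\leftrightarrow\mbox{boundary in }\eta).
\end{equation}
Passing to the limit as in (\ref{limit}) gives
\begin{equation}
\phi^0(z\leftrightarrow\infty\mbox{ in }\eta^*)
=\phi^1(-z\leftrightarrow\infty\mbox{ in }\eta). \label{order}
\end{equation}

Suppose that $\eta$ percolated under $\phi^0$. It would then percolate under
$\phi^1$. An infinite cluster contains base corners, and these are all
translates of $-z$, so the right side of (\ref{order}) would be positive. Then
$\eta^*$ would also percolate under $\phi^0$, contrary to Lemma~\ref{coex}.
This completes the proof of Theorem~\ref{bow}. For $q=1$ boundary conditions
play no role, so the percolation probability vanishes on the whole frontier.

\section{Conclusion}

We have proved that $\rho_L\rho_R=1$ is the critical frontier of the Potts
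model on the bowtie lattices, for all $q\ge1$ and any two connected
ferromagnetic cells. The ferromagnetic frontiers of
Refs.~\cite{DWL,ZSWS,SJbow} are special cases, whatever the signs of the split
bonds. The formula also solves bowtie lattices with nonplanar cells and with
multispin interactions.

We have also proved that, for $q\ge1$, the positive root of the critical
polynomial converges to $K_c$ on every periodic planar lattice. Any algebraic
argument that makes $Z_2-qZ_0$ vanish on all tori at one ferromagnetic point is
therefore a proof that this point is critical. Our method gives no rate for the
convergence, does not decide the order of the transition for $q>1$, and does
not apply to $q<1$.

\end{document}
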